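\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\F{\mathbb F}
\def\G{\mathbf G}
\def\HH{\mathbf H}
\def\T{\mathbf T}
\def\mlt#1{\mathrm{Mlt}(#1)}
\def\inn#1{\mathrm{Inn}(#1)}
\def\aut#1{\mathrm{Aut}(#1)}
\def\PSL{\mathrm{PSL}}
\def\PGL{\mathrm{PGL}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Finite simple loops and their multiplication groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify finite simple loops by their multiplication groups, up to finitely many exceptions. If the multiplication group of a sufficiently large finite simple loop is neither alternating nor symmetric, then the loop is a group, a Paige loop, the circle loop of a simple algebra, or the multiplicative loop of a semifield modulo scalars. No identity is assumed. As a consequence, only finitely many nonassociative finite simple loops have a solvable inner mapping group. We also answer two questions of Stanovsk\'y and Vojt\v{e}chovsk\'y on solvability of multiplication groups.
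\end{abstract}

\keywords{Simple loop, multiplication group, inner mapping group, primitive group, Paige loop, semifield, solvable loop.}

\subjclass[2020]{20N05, 20B15}

\maketitle

\section{Introduction}

It goes back to Albert \cite{Al} that a loop $Q$ is simple precisely when its multiplication group $\mlt Q$ is primitive. Finite simple loops are too numerous to be listed, since for almost all of them the multiplication group is alternating or symmetric, cf.\ \cite{Ca}. The natural classification problem is therefore to find the other primitive groups that occur, and the loops that give rise to them.

Since Niemenmaa and Kepka \cite{NK} characterized multiplication groups by connected transversals, this problem has been approached one family of groups at a time. The groups known to occur include the alternating groups \cite{DK}, the groups $\mathrm P\Omega_8^+(q)$ \cite{NV}, groups between $\PSL_d(q)$ and $\PGL_d(q)$ for $d\ge3$, and the Mathieu group $M_{24}$ \cite{Na}. Vesanen \cite{V1,V2} excluded $\PSL_2(q)$ and the natural actions of several other classical groups. Dr\'apal \cite{D1,D2} treated subgroups of $\mathrm{P\Gamma L}_2(q)$ and groups whose nontrivial elements fix at most two points. The general question is described as largely unanswered in \cite[Section 8]{JKNV}. Classifications of simple loops have relied on identities, the model being Liebeck's theorem \cite{L2} that a finite simple Moufang loop is a group or a Paige loop.

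Theorem \ref{Th:main} solves the problem for all loops of sufficiently large order: \emph{with finitely many exceptions, a finite simple loop whose multiplication group is neither alternating nor symmetric is a group, a Paige loop, the circle loop of a simple algebra, or the multiplicative loop of a semifield modulo scalars.} Each of these families is infinite, and exceptions do exist. The proof uses the classification of finite simple groups. It does not give an explicit bound on the exceptions.

Our starting point was the paper of Stanovsk\'y and Vojt\v{e}chovsk\'y \cite{SV}, which charts the implications between nilpotence and solvability of $Q$, $\mlt Q$ and the inner mapping group $\inn Q$. A finite loop is classically solvable if $\mlt Q$ is solvable \cite{V3}, and centrally nilpotent if $\inn Q$ is nilpotent \cite{Ma,Ni}. No implication in that chart starts from solvability of $\inn Q$, and indeed the nonassociative loops of order $5$ are simple with $\inn Q\le S_4$. We deduce from the classification that there are only finitely many simple loops of this kind. Separately, a short argument answers Problems 3.5 and 5.4 of \cite{SV}.

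The method rests on one observation: the permutation $L_yL_x^{-1}$ moves all points of $Q$ in the same way, as seen by $\mlt Q$. This fact also underlies the character theory of quasigroups of Johnson and Smith \cite{JS}. We call such permutations shifts, a term taken from graph theory \cite{LLT}. They are finite analogues of Clifford--Wolf translations, and the classification of Clifford--Wolf homogeneous manifolds by Berestovskii and Nikonorov \cite{BN} suggested the shape of our result.

Shifts are introduced in Section \ref{Sec:shifts}. In Section \ref{Sec:algebras} we construct the three families of loops that come from algebras and show how to recognize them. Section \ref{Sec:reduction} reduces the classification to almost simple groups, which occupy Sections \ref{Sec:alt}--\ref{Sec:bounded}. The main theorem is in Section \ref{Sec:main}, and the applications to solvability are in Section \ref{Sec:solv}.

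\section{Multiplication groups and shifts}\label{Sec:shifts}

Loops are finite, except in Proposition \ref{Pr:SV}. For a loop $Q$ with neutral element $1$, let $L_x(y)=xy=R_y(x)$ and
\begin{displaymath}
    \mlt Q=\langle L_x,R_x:x\in Q\rangle,\quad \inn Q=\{g\in\mlt Q:g(1)=1\}.
\end{displaymath}
Throughout, $n=|Q|$, and $G$ is a group with $\mlt Q\le G\le\mathrm{Sym}(Q)$. The number of conjugacy classes of $G$ is denoted by $k(G)$.

An \emph{orbital} is an orbit of $G$ on $Q\times Q$, and the \emph{rank} of $G$ is the number of orbitals. We call $a\in G$ a \emph{shift along} an orbital $\Delta$ if $(z,a(z))\in\Delta$ for every $z\in Q$. Conjugates of a shift along $\Delta$ are shifts along $\Delta$. The inverse of a shift is a shift, and a shift along a nondiagonal orbital has no fixed points.

\begin{lemma}\label{Lm:shift}
For all $x,y\in Q$, both $L_yL_x^{-1}$ and $R_yR_x^{-1}$ are shifts along the orbital of $(x,y)$. Consequently, a subgroup that contains all shifts along the edges of a connected $G$-invariant graph on $Q$ contains $\mlt Q$.
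\end{lemma}

\begin{proof}
The permutation $L_yL_x^{-1}$ sends $xz$ to $yz$, and $(xz,yz)$ is the image of $(x,y)$ under $R_z$. Right translations are treated dually. The last claim follows since $L_1=R_1=1$.
\end{proof}

\begin{lemma}\label{Lm:char}
Let $r$ be the rank of $G$. Then:
\begin{itemize}
\item[(i)] $n^2\le k(G)|G|$;
\item[(ii)] if a prime $p$ does not divide $n$, the permutation module $\bar\F_pQ$ is a direct sum of $r$ nonzero $G$-submodules.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a$ be a shift along $\Delta$. The sum of the permutation matrices of the conjugates of $a$ commutes with $G$ and is supported on $\Delta$, so it is a nonzero multiple of the adjacency matrix of $\Delta$. Every orbital has a shift, so the centralizer algebra is commutative. Hence, as in \cite{JS}, the permutation character is a sum of $r$ distinct irreducible characters $\chi$. Part (i) follows from $n=\sum\chi(1)$ by the Cauchy--Schwarz inequality.

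The matrix of the projection $E_\chi$ of $\mathbb CQ$ onto its $\chi$-component is constant on each orbital. The trace of $E_\chi a$ is $\chi(a)$, so the constant on $\Delta$ is $\chi(a)/n$. If $p\nmid n$, we can thus reduce the matrices $E_\chi$ modulo a prime above $p$. This gives $r$ nonzero orthogonal idempotents that commute with $G$ and sum to $1$.
\end{proof}

We will also use the classical argument behind the Hurwitz--Radon theorem.

\begin{lemma}\label{Lm:clifford}
Let $g_1,\dots,g_l$ be invertible $m\times m$ matrices over a field such that every $g_ig_j^{-1}+g_jg_i^{-1}$ is a scalar $c_{ij}$. If the matrix $(c_{ij})$ has rank $\rho$, then $2^{\rho-1}\le4m^2$.
\end{lemma}

\begin{proof}
By conjugation, $g_i^{-1}g_j+g_j^{-1}g_i=c_{ij}$ too. The matrices $\gamma_i=\left(\begin{smallmatrix}0&g_i\\ g_i^{-1}&0\end{smallmatrix}\right)$ therefore satisfy $\gamma_i^2=1$ and $\gamma_i\gamma_j+\gamma_j\gamma_i=c_{ij}$. They represent the Clifford algebra of a quadratic space with Gram matrix $(c_{ij})$. That space has a nondegenerate subspace of even dimension at least $\rho-1$, whose Clifford algebra is simple of dimension at least $2^{\rho-1}$.
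\end{proof}

\section{Loops from algebras}\label{Sec:algebras}

Algebras need not be associative or unital. If $A$ is an algebra in which $x\circ y=x+y+xy$ is a loop operation, then $(A,\circ)$ is the \emph{circle loop} of $A$.

\begin{proposition}\label{Pr:affine}
If $\mlt Q$ is primitive of affine type, then $Q$ is a group of prime order or the circle loop of a simple algebra over a prime field.
\end{proposition}

\begin{proof}
Identify $Q$ with a vector space over $\F_p$ so that the neutral element is $0$, and write $\circ$ for the loop operation. The map $xy=x\circ y-x-y$ is affine in each variable and vanishes when $x=0$ or $y=0$, so it is bilinear. The cosets of an ideal form a block system for $\mlt Q$.
\end{proof}

A \emph{semifield over $\F_q$} is a finite unital $\F_q$-algebra $D$ without zero divisors. Its multiplication induces a loop $D^*/\F_q^*$ on the points of a projective space. The link between these loops and subgroups of $\PGL_d(q)$ is due to Nagy \cite{Na}. We need a recognition result that covers semilinear groups.

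\begin{proposition}\label{Pr:semifield}
Let $Q$ be a loop on the points of the projective space of $V=\F_q^d$, where $d\ge3$ and $n>15$. If $\mlt Q\le\mathrm{P\Gamma L}_d(q)$, then $Q\cong D^*/\F_q^*$ for a semifield $D$ of dimension $d$ over $\F_q$, and $\mlt Q\le\PGL_d(q)$.
\end{proposition}

\begin{proof}
Let $\langle e\rangle$ be the neutral element. For $0\ne x\in V$, let $g_x$ be the semilinear map that induces $L_{\langle x\rangle}$ and sends $e$ to $x$. Then $g_{\lambda x}=\lambda g_x$ and $g_e=1$. Fix independent $x,x'$ and put $g=g_x^{-1}g_{x'}$, $h=g_x^{-1}g_{x+x'}$. Right translations are collineations, so for every $y\ne0$ the vectors $y,gy,hy$ span three distinct collinear points. Write $hy=\alpha(y)y+\beta(y)gy$, and note that $\alpha(e)=\beta(e)=1$. We claim that $\alpha$ and $\beta$ are constant.

Let $d\ge4$. If $y,gy,y',gy'$ are independent, then $h(y+y')=hy+hy'$ gives $\alpha(y)=\alpha(y')$ and $\beta(y)=\beta(y')$. For $(\lambda,\mu)\ne(0,0)$, the additive map $\lambda+\mu g$ is bijective. So, for a given $y\neq0$, independence fails for at most $(q+1)q^2$ vectors $y'$. As $2(q+1)q^2<q^d$, any two nonzero vectors have a common partner $y'$, and the claim follows.

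Let $d=3$, so that $q>3$. If $g$ and $h$ are not both linear, list $1,g,h$ as $f_1,f_2,f_3$ so that the field automorphism of $f_3$ differs from the other two. Polarizing $\det(f_1y,f_2y,f_3y)=0$ additively gives
\begin{displaymath}
    \sum_{\pi\in S_3}\det(f_1y_{\pi(1)},f_2y_{\pi(2)},f_3y_{\pi(3)})=0.
\end{displaymath}
Replace $y_3$ by $\lambda y_3$. By linear independence of field automorphisms, the two terms with $\pi(3)=3$ cancel, so $f_1y_1\wedge f_2y_2+f_1y_2\wedge f_2y_1=0$. Then $f_1y_1\wedge f_2y_1\wedge f_2y_2=0$ for all $y_2$, contrary to the independence of $f_1y_1$ and $f_2y_1$. Hence $g,h$ are linear, and the cubic form $\det(y,gy,hy)$ is the zero polynomial. Since $g$ has no eigenvalue in $\F_q$, over $\bar\F_q$ it is diagonal with distinct entries $\lambda_i$. Setting the $i$th coordinate of $y$ to zero shows that $h$ is diagonal too, say with entries $\mu_i$. Then $\det(1,\lambda_i,\mu_i)=0$, so $h$ is a linear combination of $1$ and $g$. This proves the claim.

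We now have $g_{x+x'}=g_x+g_{x'}$. Evaluating at $\lambda e$ shows that $g_x$ and $g_{x'}$ have the same field automorphism, so every $g_x$ is linear. Thus $x\cdot y=g_xy$ makes $V$ the required semifield.
\end{proof}

The \emph{Paige loop} over $\F_q$ consists of the split octonions of norm $1$, modulo $\pm1$. It is simple, and its multiplication group is $\mathrm P\Omega_8^+(q)$, see \cite{NV}.

More generally, let $V=\F_q^m$ carry either a quadratic form $N$ with nondegenerate polar form $B$, or a nondegenerate hermitian form $B$, linear in the second variable, with $N(v)=B(v,v)$. The orthogonal or unitary \emph{sphere} of $V$ is the set of points $\langle v\rangle$ spanned by \emph{unit vectors}, that is, by vectors with $N(v)=1$. A \emph{semi-isometry} is a $\sigma$-semilinear map $g$ with $N(gv)=N(v)^\sigma$. Any semisimilarity that preserves the sphere is a scalar multiple of a semi-isometry. A \emph{spherical loop} is a loop on a sphere whose translations are all induced by semi-isometries.

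\begin{proposition}\label{Pr:sphere}
\begin{itemize}
\item[(i)] If $m$ exceeds an absolute constant, there are no spherical loops.
\item[(ii)] If $m\ge6$ is fixed and $q$ is large, every orthogonal spherical loop is a Paige loop.
\end{itemize}
\end{proposition}

\begin{proof}
Let $G$ be the group induced by all semi-isometries. For a semi-isometry $g$ with field automorphism $\sigma$, put $f(v)=B(v,gv)$.

(i) Let $c=1$ if $V$ is orthogonal and $q$ is even, and $c=0$ otherwise. Suppose that $g$ induces a shift along the orbital of $(\langle x\rangle,\langle y\rangle)$, where $x,y$ are unit vectors with $B(x,y)=c$. Then $f(v)=c$ for every unit vector $v$.

Call $v,w$ \emph{separated} if $B(v,w)=B(v,gw)=B(w,gv)=0$. Both $N$ and $f$ are additive on separated vectors. The vectors separated from two given ones form a subspace of codimension at most $6$, which contains unit vectors. So for any $v\in V$ there are unit vectors $w_1,w_2$ such that $v,w_1,w_2$ are pairwise separated. If $c=1$, then $1=f(\lambda w_1+(1+\lambda)w_2)=1+\lambda+\lambda^\sigma$ for all $\lambda$, so $\sigma=1$. In either case $f-cN$ vanishes on all multiples of unit vectors. Since some $v+\lambda_1w_1+\lambda_2w_2$ is a unit vector, we get $f(v)=cN(v)$. For $c=0$ this implies $B(v,gw)=-B(w,gv)$. Scaling $v$ then shows that $\sigma$ is trivial if $V$ is orthogonal, and has order $2$ if $V$ is unitary.

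If $V$ is unitary, take three pairwise orthogonal points $x,y,z$. In the equation $L_xL_z^{-1}=(L_xL_y^{-1})(L_yL_z^{-1})$, all three shifts have the field automorphism of order $2$, which is absurd.

If $V$ is orthogonal, let $l$ be the even number among $m-3$ and $m-2$. The quadratic space with a basis of $l$ unit vectors $x_i$ and $B(x_i,x_j)=c$ for $i\ne j$ is nondegenerate, so it embeds in $V$. Let $g_i$ be a linear isometry inducing $L_{\langle x_i\rangle}L_{\langle x_1\rangle}^{-1}$. Polarizing $f=cN$ for $g=g_ig_j^{-1}$ gives $g_ig_j^{-1}+g_jg_i^{-1}=c$ for $i\neq j$. By Lemma \ref{Lm:clifford}, $2^{m-4}\le4m^2$.

(ii) Let $g$ induce any shift. We claim that $g$ is linear and $f$ is a multiple of $N$. Replacing $g$ by $g^{-1}$ if necessary, we have $\lambda^\sigma=\lambda^e$ with $e\le\sqrt q$. Then $f=\sum b_{ij}v_iv_j^e$ for an invertible matrix $(b_{ij})$. The values of $f$ on unit vectors agree up to sign and field automorphisms, so there are at most $2\log_2q$ of them. If $f$ were not constant on the irreducible quadric $N=1$ over $\bar\F_q$, each value would be taken at $O(q^{m-3/2})$ unit vectors. But there are about $q^{m-1}$ unit vectors. So $f$ is a constant $c$ on the quadric, and $f^2=c^2N^{e+1}$ by homogeneity. If $e>1$, then $N^2$ divides $f$, whereas the gradient $(\sum_jb_{ij}v_j^e)_i$ of $f$ vanishes only at $0$. Hence $e=1$ and $f=cN$.

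Let the unit vector $u$ span the neutral element. For a unit vector $x$, let $g_x$ be the isometry that induces $L_{\langle x\rangle}$ and sends $u$ to $x$. The claim, applied to $g_yg_x^{-1}$, gives
\begin{displaymath}
    B(g_xv,g_yv)=B(x,y)N(v),
\end{displaymath}
the constant being found by setting $v=u$. Choose a basis of unit vectors $x_i$ and define $(\sum\xi_ix_i)\cdot v=\sum\xi_ig_{x_i}v$. Then $N(x\cdot v)=N(x)N(v)$. If $x,v$ are unit vectors, the vectors $g_{x_i}v$ form a basis and are all orthogonal to $g_xv-x\cdot v$, so $g_xv=x\cdot v$. Thus $V$ is a composition algebra with identity $u$, and $Q$ is its loop of unit vectors modulo $\pm1$. A composition algebra of dimension at least $6$ over a finite field is the split octonion algebra \cite[Chapter 1]{SpV}.
\end{proof}

\section{Reduction to almost simple groups}\label{Sec:reduction}

The results of this section hold for loops of every order. We identify a nonabelian finite simple group $T$ with its group of inner automorphisms.

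\begin{lemma}\label{Lm:inv}
Let $\sigma,\tau\in\aut T$. If $y^{-1}\sigma y\tau$ is an involution of $T$ for every $y\in T$, then $\sigma=1$ or $\tau=1$.
\end{lemma}

\begin{proof}
The sets $X=\sigma^T$ and $Y=\tau^T$ are conjugacy classes of $\langle T,\sigma\rangle=\langle T,\tau\rangle$, and $uv$ is an involution for all $u\in X$, $v\in Y$. From $u^2(u^{-1}vu)=v^{-1}$ we get $u^2Y=Y^{-1}$. The subgroup $\{t\in T:tY=Y\}$ is normal in $T$. It is not $T$, since $\sigma^{-1}\notin Y$, so it is trivial. Hence $u^2$ does not depend on $u\in X$. It thus centralizes $T$, and $u^2=1$. By symmetry $v^2=1$, so $X$ and $Y$ commute elementwise. If $\sigma\ne1$, then $\langle X\rangle\ge T$, and therefore $\tau=1$.
\end{proof}

\begin{theorem}\label{Th:reduction}
The multiplication group of a nonassociative finite simple loop is affine or almost simple.
\end{theorem}

\begin{proof}
Suppose that $G=\mlt Q$ is primitive but neither affine nor almost simple. By the O'Nan--Scott theorem \cite{LPS1}, either $G$ preserves a product structure $Q=\Lambda^k$ with $k\ge2$ and $|\Lambda|\ge5$, or $G$ is of diagonal type with socle $T^k$, $k\ge2$.

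\emph{Product structure.} Join two points if they differ in exactly one coordinate. An element that permutes the coordinates nontrivially moves at least two of them. It changes each of these two entries of a random point with probability $1-1/|\Lambda|$, so it changes both entries of some point. It is therefore not a shift along an edge. By Lemma \ref{Lm:shift}, $G$ fixes every coordinate, contrary to primitivity.

\emph{Diagonal type, $k\ge3$.} The points are the tuples $(y_i)\in T^k$ modulo right multiplication by constant tuples. Elements of $G$ have the form $(y_i)\mapsto(\sigma_iy_{\pi(i)}\tau^{-1})$, where $\pi\in S_k$, $\tau\in\aut T$ and $\sigma_i\in T\tau$. Join $(y_i)$ and $(z_i)$ if all but exactly one of the elements $y_i^{-1}z_i$ are equal. This graph is connected and invariant. For a shift along an edge, the elements $w_i=y_i^{-1}\sigma_iy_{\pi(i)}$ take only two values, whatever $(y_i)$ is.

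Suppose that $\pi(i)\ne i$, let $j\ne i$, and choose the tuple at random. If $(i\,j)$ is not a cycle of $\pi$, then $w_i$ involves a variable absent from $w_j$, so $w_i=w_j$ with probability $1/|T|$. If $(i\,j)$ is a cycle, then $w_i=w_j$ means $w_i^2=y_i^{-1}\sigma_i\sigma_jy_i$, where $w_i$ is uniform in $T\tau$ for fixed $y_i$. Now $(tw)^2=w^2$ holds only if $w$ inverts $t$, and an automorphism of a nonabelian group inverts at most $3/4$ of its elements. So the probability is at most $3/4$. Since $3/4+2/60<1$, the elements $w_i$, $w_{\pi(i)}$ and any third $w_j$ are distinct for some tuple, a contradiction. By Lemma \ref{Lm:shift}, $G$ normalizes all $k$ factors. But a primitive group has at most two minimal normal subgroups.

\emph{Diagonal type, $k=2$.} Here we identify the set $Q$ with $T$, and products are taken in $\aut T$. Each element of $G$ has the form $y\mapsto\sigma y\tau$, or is \emph{reversing}, of the form $y\mapsto\sigma y^{-1}\tau$. The order of $y^{-1}z$ depends only on the orbital of $(y,z)$. Let $C$ be the set of involutions of $T$ that are central in some Sylow $2$-subgroup, and join $y,z$ if $y^{-1}z\in C$. This graph is invariant. As $T$ is simple, it is connected and not bipartite.

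We claim that a shift along an edge is of one of three kinds:
\begin{displaymath}
    y\mapsto ty,\qquad y\mapsto yt,\qquad y\mapsto\sigma y^{-1}\sigma,
\end{displaymath}
where $t\in C$, and $z^2\in C$ for all $z\in T\sigma$. For a nonreversing shift this is Lemma \ref{Lm:inv}. For a reversing one, $z^2\sigma^{-1}\tau\in C$ for all $z=y^{-1}\sigma\in T\sigma$. Since $T$ is nonabelian, $z^2\ne1$ for some such $z$, and Lemma \ref{Lm:inv} gives $\sigma^{-1}\tau=1$. This proves the claim.

All three kinds are involutions, so we can assign to an edge $\{x,x'\}$ the kind of $L_{x'}L_x^{-1}$. Suppose that the edges $\{x,x'\}$ and $\{x,x''\}$ are of different kinds, the first being earlier in the list. Then $a=L_{x'}L_{x''}^{-1}$ is the product of their shifts, and $y^{-1}a(y)$ is one of
\begin{displaymath}
    (y^{-1}ty)\,t',\qquad (y^{-1}t\sigma)^2\,(\sigma^{-1}t\sigma),\qquad (y^{-1}\sigma)^2\,t.
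\end{displaymath}
In each case the second factor is a fixed element of $C$, and the first ranges over a nonempty union of $T$-classes in $C$. Some element of this union commutes with the second factor, by the choice of $C$, and some element does not. So the order of $y^{-1}a(y)$ is not constant, although $a$ is a shift.

Hence all edges are of the same kind. It is not the third, for then the set of $x$ with $L_x$ reversing would give a bipartition. So the $L_x$ are all the left multiplications of $T$ or all the right multiplications of $T$. They form a group, and $Q$ is associative.
\end{proof}

\section{Alternating groups and parabolic actions}\label{Sec:alt}

In Sections \ref{Sec:alt}--\ref{Sec:bounded}, the group $G\ge\mlt Q$ is primitive and almost simple, with socle $S$, and $M$ is the stabilizer of $1$ in $S$. Since $k(G)\le|G:S|\,k(S)$, Lemma \ref{Lm:char}(i) gives
\begin{equation}\label{Eq:large}
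    |M|^2\ge\frac{|S|}{k(S)\,|G:S|^2}.
\end{equation}
For groups of Lie type, we use the bound $k(S)\le27.2\,q^r$ of \cite{FG}, where $r$ is the rank of the ambient algebraic group. For Suzuki and Ree groups, $q^2$ is here the size of the field.

\begin{proposition}\label{Pr:alt}
If $S\cong A_m$ with $m$ large, then $n=m$.
\end{proposition}

\begin{proof}
A primitive group of degree $m$ not containing $A_m$ has order less than $4^m$ \cite{PS}, and $k(S)\le2^m$. So \eqref{Eq:large} shows that $G$ acts on the $k$-subsets of $\{1,\dots,m\}$ with $k<m/2$, or on the partitions into blocks of size $c$ with $2\le c\le m/2$. For $a\in G$, let $s$ be the number of elements of $\{1,\dots,m\}$ moved by $a$.

In the first case, let $k\ge2$ and take a shift $a$ with $|aX\setminus X|=1$ for all $k$-subsets $X$. Averaging over $X$ gives $s\,k(m-k)=m(m-1)$. Hence $m-s\ge k$, and $a$ fixes a $k$-subset, a contradiction.

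In the second case, take a shift $a$ such that $aP$ always arises from $P$ by exchanging two elements of different blocks. Exactly $2(c-1)$ two-element sets lie in a block of $P$ but not in a block of $aP$. For random $P$, a given two-element set moved by $a$ has this property with probability at least
\begin{displaymath}
    \frac{c-1}{m-1}\Bigl(1-\frac{c-1}{m-3}\Bigr)\ge\frac{c-1}{3(m-1)}.
\end{displaymath}
At least $s(m-2)/2$ two-element sets are moved, so $s\le12$. If $c<12$, place the moved elements in different blocks. Then $a$ changes $s$ blocks, so $s=2$. In any case $s\le c$, and $a$ fixes a partition, a contradiction.
\end{proof}

\begin{proposition}\label{Pr:parabolic}
Let $S$ be a large group of Lie type and $M$ a parabolic subgroup. Then either $S=\PSL_d(q)$ acts on points or hyperplanes, or $M$ is a Borel subgroup and $S$ is of type ${}^2A_2$, ${}^2B_2$ or ${}^2G_2$.
\end{proposition}

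\begin{proof}
Let $p$ be the characteristic, so $p\nmid n$. The set $Q$ consists of the flags of some type $J$ in the building of $S$. By primitivity, $G$ permutes $J$ transitively, so $|J|\le3$.

By \cite{Cu}, a simple $\bar\F_pS$-module $V$ has a unique line invariant under a given Borel subgroup. Moreover, $V$ is determined by the character of that subgroup on the line and by the stabilizer of the line. So $\mathrm{Hom}_S(\bar\F_pQ,V)=V^M$ has dimension at most $1$. A module with $V^M\ne0$ is determined by a parabolic subgroup containing $M$, that is, by a subset of $J$. Let $r$ be the rank of $G$. Each of the $r$ summands in Lemma \ref{Lm:char}(ii) has a nonempty $G$-invariant set of simple $S$-quotients, and these sets are disjoint. As $G$ has $|J|+1$ orbits on subsets of $J$, we obtain $r\le|J|+1$.

Suppose that $|J|\ge2$. Then $J$ is invariant under opposition. Take a chamber and change its vertices with types in $J$ one at a time. This gives pairs of flags differing in exactly $0,1,\dots,|J|$ vertices. In the last pair, some vertex of the first flag is within two edges of every vertex of the second. Edges of an irreducible spherical building have length less than $\pi/2$, so this pair is not opposite. Opposite pairs give one more orbital, a contradiction.

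Hence $|J|=1$ and $G$ is $2$-transitive. The $2$-transitive parabolic actions are those stated \cite{CKS}.
\end{proof}

\section{Classical groups of large dimension}\label{Sec:classical}

Let $S$ be classical with natural module $V=\F_q^m$, where $q$ is a square in the unitary case. In this section $m$ exceeds a suitable absolute constant, and $q$ is arbitrary.

\begin{proposition}\label{Pr:classical}
The subgroup $M$ is parabolic.
\end{proposition}

By \eqref{Eq:large}, $|M|\ge|S|^{1/2-o(1)}$ as $m\to\infty$. We apply Aschbacher's theorem, with the orders of the geometric subgroups from \cite[Chapter 4]{KL} and the bounds of \cite{L1} for the other subgroups. If $M$ is not parabolic, then $Q$ is an orbit of one of the following kinds of objects, since all remaining maximal subgroups have order at most $|S|^{1/3+o(1)}$:
\begin{itemize}
\item[(a)] nonsingular points of a unitary or orthogonal space;
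\item[(b)] pairs $\{U,W\}$ with $V=U\oplus W$ and $\dim U<m/2$, where $S$ is linear;
\item[(c)] nondegenerate subspaces of dimension $k$, where $2\le k\le m/2$;
\item[(d)] quadratic forms polarizing to the symplectic form of $S$, where $q$ is even;
\item[(e)] decompositions of $V$ into two halves, or $\F_{q^2}$-structures on $V$;
\item[(f)] $\F_{\sqrt q}$-structures on $V$, up to scalars;
\item[(g)] nondegenerate symmetric, alternating or hermitian forms up to scalars, where $S$ is linear.
\end{itemize}
Case (a) is excluded by Proposition \ref{Pr:sphere}(i). The next three lemmas exclude the others.

\begin{lemma}
Cases (b) and (c) do not occur.
\end{lemma}

\begin{proof}
(b) Take a shift $a\ne1$ such that every pair has a member in common with its image. Suppose that $a$ is a collineation. It moves some subspace $U$ of the given dimension, so it fixes every complement of $U$. But then it fixes $U$. If $a$ is a duality, every complement of $U$ equals $aU$ or $a^{-1}U$, which is also absurd.

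(c) Here $Q$ consists of all subspaces isometric to a given one. By the order formulas for classical groups, these form a proportion at least $c_0$ of all $k$-subspaces, where $c_0>0$ is absolute. If $U\in Q$, $0\neq w\in U^\perp$ is singular and $\ell\ne0$ is a functional on $U$, then $\{u+\ell(u)w:u\in U\}\in Q$. So there is a shift, represented by a semilinear map $a$, with $\dim(U+aU)=k+1$ for all $U\in Q$.

Choose at random a $k$-subspace $U$ of $V$ and a point $\langle u\rangle\le U$. If $U\in Q$, the vectors $u\in U$ with $au\in U$ form a hyperplane of $U$. So $au\in U$ with probability at least $c_0/(q+1)$. For a given point not fixed by $a$, the probability is at most $q^{k-m}$. Hence $a$ fixes at least $c_1q^{m-2}$ points, where $c_1>0$ is absolute.

If $a$ is not linear, each equation $av=\lambda v$ has at most $q^{m/2}$ solutions. If $a$ is linear, this holds for all but one $\lambda$. So $a$ is linear and has an eigenspace of bounded codimension. That eigenspace contains a nondegenerate subspace of bounded codimension, and hence a member of $Q$. Thus $a$ has a fixed point in $Q$, a contradiction.
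\end{proof}

\begin{lemma}
Case (d) does not occur.
\end{lemma}

\begin{proof}
Let $B$ be the symplectic form, and let the quadratic form $N$ be the neutral element. The quadratic forms polarizing to $B$ are the forms $N+B(v,\cdot)^2$ with $v\in V$. Such a form has the type of $N$ if and only if $\nu(v)=\Tr_{\F_q/\F_2}N(v)$ is zero. View $V$ as a space of dimension $d\ge m$ over $\F_2$. Then $\nu$ is a quadratic form with nondegenerate polar form $\beta$, we have $Q=\{v:\nu(v)=0\}$, and $G$ acts on $V$ by affine maps preserving $\nu$.

We first note that a function $f:V\to\F_2$ of degree at most $2$ that vanishes on $Q$ is $0$ or $\nu$. Indeed, given $v,v'\notin Q$, choose $w\notin Q$ orthogonal to both with respect to the polar forms of $f$ and $\nu$. Then $v+w$ and $v'+w$ lie in $Q$, so $f(v)=f(w)=f(v')$.

Choose an affine basis of $V$ in $Q$, and extend $x\mapsto L_x$ affinely from it. This gives a biaffine operation $\circ$ on $V$. For $y\in Q$ it satisfies $x\circ y=R_y(x)$ for all $x\in V$. Hence, for $x\in Q$, it satisfies $x\circ y=L_x(y)$ for all $y\in V$. So $\nu(x\circ y)+\nu(x)+\nu(y)$ vanishes if $x\in Q$ or $y\in Q$. By the previous paragraph, it equals $\varepsilon\nu(x)\nu(y)$ for some $\varepsilon\in\F_2$. Let $g_x$ be the linear part of $y\mapsto x\circ y$, and let ${}^*$ denote the adjoint with respect to $\beta$. Polarizing in $y$ yields
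\begin{displaymath}
    g_x^*g_x=1+\varepsilon\nu(x).
\end{displaymath}
If $\varepsilon=0$ and $x\notin Q$, then $y\mapsto x\circ y$ is a bijection interchanging $Q$ and $V\setminus Q$. These sets have different sizes, so $\varepsilon=1$.

The entries of $g_xg_x^*+1$ have degree at most $2$ and vanish on $Q$, so $g_xg_x^*=1+\nu(x)E$ for a fixed matrix $E$. For $x\notin Q$ we get $(1+E)g_x=g_xg_x^*g_x=0$. Since $g_0=1$ is a sum of three such $g_x$, we have $E=1$.

For $x\in Q$ put $s_x=g_x+g_x^{-1}$. Let $x,y\in Q$, and apply both identities to $g_{x+y}=1+g_x+g_y$. We obtain
\begin{displaymath}
    g_x^{-1}g_y+g_y^{-1}g_x=\beta(x,y)+s_x+s_y=g_yg_x^{-1}+g_xg_y^{-1}.
\end{displaymath}
The right side is the conjugate of the left side by $g_x$, so $g_x$ commutes with $s_y$. Restrict to a common eigenspace of the $s_x$ over $\bar\F_2$, with eigenvalues $\lambda_x$. The matrix $(\beta(x,y)+\lambda_x+\lambda_y)_{x,y\in Q}$ has rank at least $d-2$. Lemma \ref{Lm:clifford} gives $2^{d-3}\le4d^2$, a contradiction.
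\end{proof}

\begin{lemma}
Cases (e), (f) and (g) do not occur.
\end{lemma}

\begin{proof}
Let $\hat S\le\mathrm{SL}(V)$ be the quasisimple classical group covering $S$. We use the following consequence of Witt's lemma. For bounded $j$, the stabilizer in $\hat S$ of $j$ vectors has orbits of size at least $q^{m-O(1)}$ on the vectors outside their span. The same holds for covectors, and if $S$ is linear we may fix vectors and covectors simultaneously.

The \emph{support} of an element of $\PGL(V)$ is the least rank of $g-1$ over the matrices $g$ representing it. At most $q^{2sm}$ elements have support at most $s$. Define a $G$-invariant metric on $Q$ by taking the least support of an element of $G\cap\PGL(V)$ that maps one point to the other. In the present cases $n\ge|S|^{1/3}>q^{10m}$, and $S$ is generated by elements of support at most $2$. So some orbital consists of pairs at distance $6$ or $7$. Its valency $\kappa$ is at most $q^{14m}$. Let $a$ be a shift along it.

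\emph{Step 1: $a$ is linear, of bounded support $s\ge6$.} Consider the normal subset $X=\{b^{-1}c:b,c\in a^S\}$ of $S$. It maps any point to at most $\kappa^2$ points. By a theorem of Liebeck and Shalev \cite[Theorem 1.1]{LS}, $X^i=S$ for some $i=O(\log|S|/\log|X|)$. From $|S|^{1/3}\le n\le\kappa^{2i}$ we obtain $|a^S|\le|X|\le q^{Cm}$ for an absolute integer $C$.

Suppose that $a$ is semilinear and $v_1,\dots,v_j,av_1,\dots,av_j$ are independent, with $j=C+1$. Conjugating by the stabilizer of $v_1,\dots,v_j$ gives $q^{jm-O(1)}$ conjugates of $a$, which is too many. The same count, with independent covectors $av_1,\dots,av_j$, shows that $a$ is not a duality. So we may take such a system with $j\le C$ maximal. Let $W$ be its span and $V_0$ a complement of $W$. By maximality, $av\in W+\langle v\rangle$ for every $v\in V_0$. Every nonzero vector is thus an eigenvector of the semilinear map $V_0\to V/W\cong V_0$ induced by $a$. That map is nonzero, so it is linear and scalar. Hence $a$ is linear, with support $s\le4C$. The choice of the orbital forces $s\ge6$.

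\emph{Step 2: an invariant.} Let $V'=V$ in cases (e), (f), and $V'=V^*$ in case (g). To $x\in Q$ we attach a set $\Theta_x$ of maps $V\to V'$. In (e), these are the nonscalar elements of the algebra $\F_q\times\F_q$ or $\F_{q^2}$ that defines $x$. In (f), they are the nonzero multiples of the semilinear involution that defines $x$. In (g), they are the nonzero multiples of the form. Put
\begin{displaymath}
    \delta(x,y)=\min\{\rk(\theta-\theta'):\theta\in\Theta_x,\ \theta'\in\Theta_y\}.
\end{displaymath}
This function is $G$-invariant. For dualities, note that the rank of a difference is unchanged when both maps are transposed or both are inverted.

Let $a$ act on $V$ as $1+D$ and on $V'$ as $1+D'$, where $D$ and $D'$ have rank $s$. Fix $\theta\in\Theta_1$. Distinct members of $\Theta_1$ differ by a map of rank at least $m/2$, while $a$ changes each member by a map of rank at most $2s$. It follows that
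\begin{displaymath}
    \delta(1,a(1))=\rk(\theta D-D'\theta).
\end{displaymath}
Since $a$ is a shift, this rank is the same for all $S$-conjugates of $a$. We show that it is not.

\emph{Step 3: the rank is $2s$ for some conjugate.} The rank is $2s$ provided that $\theta v\notin\im D'$ for all nonzero $v\in\im D$, and $\theta^{\mathsf T}\phi\notin\im D^{\mathsf T}$ for all nonzero $\phi\in\im D'^{\mathsf T}$. Conjugate by a random $g\in\hat S$, and fix $0\ne v\in\im D$ and $v'\in\im D'$. We claim that $\theta(gv)=gv'$ with probability at most $q^{-m/2+O(1)}$. If $v'$ is zero or a multiple of $v$, this holds because each equation $\theta u=\lambda u$ has at most $q^{m/2}$ solutions. Otherwise, once $gv$ is given, $gv'$ is uniformly distributed on at least $q^{m-O(1)}$ values. There are at most $q^{2s}$ pairs $(v,v')$, and the transposed condition is treated in the same way. So both conditions hold with positive probability.

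\emph{Step 4: the rank is less than $2s$ for some conjugate.} The image of $\theta D-D'\theta$ lies in $\theta(\im D)+\im D'$. So it suffices to arrange that $u\in\im D$ and $\theta u\in\im D'$ for some $u\ne0$.

In (e) and (f), the Chevalley--Warning theorem over the prime field gives $u\ne0$ with $\langle u,\theta u\rangle$ totally singular, a condition that is vacuous if $S$ is linear. As $s\ge6$, the space $\im D=\im D'$ contains a totally singular $2$-space, and $S$ is transitive on these. In (g), choose $u\ne0$ with $(\theta u)(u)=0$, and nonzero $v\in\im D$, $\phi\in\im D'$ with $\phi(v)=0$. Some element of $\mathrm{SL}(V)$ maps $(v,\phi)$ to $(u,\theta u)$.
\end{proof}

This completes the proof of Proposition \ref{Pr:classical}.

\section{Groups of bounded rank}\label{Sec:bounded}

Now let $S=(\G^F)'$, where $\G$ is an adjoint simple algebraic group in characteristic $p$ with a fixed root system $\Phi$, and $F$ is a Steinberg endomorphism. Let $q$ be the level of $F$, so that $|S|$ has the order of magnitude $q^{\dim\G}$ and $|G:S|=O(\log q)$. Implied constants may depend on $\Phi$.

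\begin{proposition}\label{Pr:bounded}
If $q$ is large, then $S=\PSL_d(q)$ acts on points or hyperplanes, or $Q$ is a Paige loop.
\end{proposition}

By \eqref{Eq:large}, $|M|\ge cq^{|\Phi^+|}/\log q$ for a constant $c>0$. For $\Phi=A_1$ we use Dickson's list of subgroups. Otherwise $|M|^3\ge|S|$, and all such point stabilizers in almost simple primitive groups are listed by Alavi and Burness \cite[Theorems 4, 5 and 7]{AB}. We discard the entries that violate our stronger bound, and apply Proposition \ref{Pr:parabolic}. Apart from the actions on projective spaces, the following possibilities remain.
\begin{itemize}
\item[(A)] $S\cong\mathrm P\Omega_m^\pm(q)$ acts on nonsingular points, with $m\ge6$ even; or $M=G_2(q)$ and $S$ is $\Omega_7(q)$, or $\mathrm{Sp}_6(q)$ with $q$ even. This includes the symplectic subgroups in type $A_3$ and, by triality, the spin subgroups in type $D_4$.
\item[(B)] $M$ is a Borel subgroup, and $S$ is of type ${}^2A_2$, ${}^2B_2$ or ${}^2G_2$.
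\item[(C)] $M\le\HH$ for a proper closed subgroup $\HH$ with $\HH^\circ$ reductive of maximal rank.
\item[(D)] $M\le\G^\theta$ for a Steinberg endomorphism $\theta$ with $\theta^j=F$, where $j=2$, or $j=3$ and $\Phi=A_1$.
\item[(E)] $M\le\G^\theta$ for an outer automorphism $\theta$ of the algebraic group $\G$, of order $2$ or $3$, where $(\G,\G^\theta)$ is of type $(A_{m-1},\mathrm{Sp}_m)$ with $m\ge6$, $(D_4,G_2)$ or $(E_6,F_4)$; or $p$ is odd and the type is $(A_{m-1},\mathrm{SO}_m)$ with $m\ge3$, $(D_m,B_kB_{m-k-1})$ with $1\le k\le m-2$, or $(E_6,C_4)$.
\end{itemize}

In case (A), $Q$ is an orthogonal spherical loop. For $M=G_2(q)$ this is because $S$ is transitive on the sphere of its $8$-dimensional spin module, with stabilizer $G_2(q)$ \cite{LPS2}, and $G$ is generated by $S$ and field automorphisms. So $Q$ is a Paige loop by Proposition \ref{Pr:sphere}(ii).

It remains to exclude (B)--(E). Suppose that one of them, with $\Phi$ and the type fixed, occurs for a sequence of loops with $q\to\infty$. We will pass to algebraic groups in two steps.

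First, choose $x_0$ so that the coset $SL_{x_0}$ contains at least $n/|G:S|$ left translations, and choose $y_0$ similarly for right translations. The isotopic loop $u*v=R_{y_0}^{-1}(u)\,L_{x_0}^{-1}(v)$ has the translations $L_xL_{x_0}^{-1}$ and $R_yR_{y_0}^{-1}$. After replacing $Q$ by this loop, both sets
\begin{displaymath}
    A=\{x\in Q:L_x\in S\},\qquad B=\{y\in Q:R_y\in S\}
\end{displaymath}
have at least $n/|G:S|$ elements.

Second, take a nonprincipal ultraproduct along the sequence, keeping the same letters for all objects. Then $\G$ is an adjoint simple group over an algebraically closed field $K$. Call a subset of $S$ \emph{big} if it is an ultraproduct of subsets of density at least $1/|G:S|$. In case (D), let $\G^*=\G\times\G$ and embed $S$ in $\G^*$ by $g\mapsto(g,\theta(g))$. In the other cases let $\G^*=\G$.

\begin{lemma}\label{Lm:dense}
Every big subset of $S$ is Zariski dense in $\G^*$.
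\end{lemma}

\begin{proof}
Since $|G:S|=O(\log q)$, it suffices to show that a hypersurface of bounded degree in $\G^*$ contains a proportion $O(q^{-1/3})$ of the finite group $S$. For $\G^*=\G$, this follows from the Larsen--Pink inequality $|Z\cap S|=O(|S|^{\dim Z/\dim\G})$ for subvarieties $Z$ of bounded complexity \cite[Sections 3 and 4]{LP}.

Consider (D), and suppose that $\theta$ is a Frobenius map over $\F_{q_0}$, where $q_0^j=q$. The tuples $(g,\theta(g),\dots,\theta^{j-1}(g))$ with $g\in\G^F$ are the $\F_{q_0}$-points of a form of $\G^j$, obtained by restriction of scalars. A hypersurface of bounded degree contains $O(q_0^{j\dim\G-1})$ of them.

Otherwise $\theta$ is of Suzuki or Ree type, $p\le3$, and $F=\theta^2$ is split. Parametrize the big Bruhat cell, which contains all but a proportion $O(1/q)$ of $\G^F$, by root and torus coordinates in $\F_q$. Up to signs and a reordering of the root subgroups, $\theta$ permutes these coordinates and raises them to the powers $\sqrt{q/p}$ and $\sqrt{pq}$. For large $q$, a nonzero function of bounded degree in $(g,\theta(g))$ thus becomes a nonzero Laurent polynomial of degree $O(\sqrt q)$. It vanishes at a proportion $O(q^{-1/2})$ of the points.
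\end{proof}

\begin{lemma}
Case (B) does not occur.
\end{lemma}

\begin{proof}
Here $Q$ lies in the flag variety $X$ of $\G$, and $A,B$ are dense in $X$ by Lemma \ref{Lm:dense}. The set
\begin{displaymath}
    Z=\{(x,g)\in X\times\G:g(y)=R_y(x)\text{ for all }y\in B\}
\end{displaymath}
is closed and contains $(x,L_x)$ for every $x\in A$. Its projection to $X$ therefore contains a dense open set. Since $\G$ has rank $2$, there is an equivariant map $\pi$ from $X$ onto $\G/\mathbf P$, with $\mathbf P$ a maximal parabolic subgroup, whose fibers are projective lines. So there are $(x,g),(x',g')\in Z$ with $x\ne x'$ and $\pi(x)=\pi(x')$. Then $g$ and $g'$ agree on the dense subset $\pi(B)$ of $\G/\mathbf P$, so $g=g'$. But now $R_y(x)=R_y(x')$ for $y\in B$, a contradiction.
\end{proof}

In each remaining case we will find a nonconstant morphism $\varphi$ from $\G^*$ to an affine space that is constant on the double cosets $MgM$. Given $\varphi$, let $\Sigma$ be the set of elements $t$ of a maximal torus of $\G^*$ such that $\varphi$ is constant on the conjugacy class of $t$. This set is closed and invariant under the Weyl group. Put $\mathcal A=\{L_x:x\in A\}$.

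\begin{lemma}\label{Lm:sigma}
The set $\varphi(\mathcal A)$ is dense in $\varphi(\G^*)$. The semisimple part of every $a\in\mathcal A$ is conjugate to some $t\in\Sigma$, and $\varphi(a)=\varphi(t)$.
\end{lemma}

\begin{proof}
The set $\mathcal AM$ is big and $\varphi(\mathcal AM)=\varphi(\mathcal A)$, which gives the first claim. In each of the finite groups, the $S$-conjugates of a shift $a\in S$ map $1$ into a single orbit of the stabilizer $G_1$. So they lie in at most $|G:S|$ double cosets of $M$. Hence, for $a\in\mathcal A$, the morphism $g\mapsto\varphi(g^{-1}ag)$ is constant on a big set, and so on $\G^*$. Finally, the closure of the class of $a$ contains the class of its semisimple part.
\end{proof}

\begin{lemma}
Case (C) does not occur.
\end{lemma}

\begin{proof}
Up to conjugacy, each subgroup $\HH$ contains the standard maximal torus $\T$ and is determined by a set of roots and a subgroup of the Weyl group. So the ultraproduct $\HH$ is a closed subgroup of the same kind over $K$.

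The variety $\G/\HH^\circ$ is affine \cite{Ri}. In it, the $\HH^\circ$-orbit of any $\T$-fixed point is closed. Indeed, its orbit under a Borel subgroup of $\HH^\circ$ containing $\T$ is an orbit of a unipotent group, hence closed, and the flag variety of $\HH^\circ$ is complete. Let $\alpha$ be a root that is not a root of $\HH^\circ$, and let $n_\alpha$ represent its reflection. The centralizer of $(\ker\alpha)^\circ$ in $\HH^\circ$ is $\T$, so $n_\alpha\notin\HH^\circ$. Thus the points $\HH^\circ$ and $n_\alpha\HH^\circ$ lie in distinct closed orbits, and an invariant function separates them.

So $K[\G]$ contains a nonconstant invariant of $\HH^\circ\times\HH^\circ$. As $\HH/\HH^\circ$ is finite, it also contains a nonconstant invariant $\varphi$ of $\HH\times\HH$. But $\varphi$ is constant on $\T\le\HH$, contrary to Lemma \ref{Lm:sigma}.
\end{proof}

For the last two cases, let $\chi(g)$ be the characteristic polynomial of $\Ad g$. We need the following observation. If $\lambda,\mu\ne0,1$, then the trace of
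\begin{equation}\label{Eq:sl2}
    \mathrm{diag}(\lambda,1)^{-1}\,g^{-1}\,\mathrm{diag}(\mu,1)\,g
\end{equation}
is a nonconstant function of $g\in\mathrm{SL}_2(K)$, while the determinant is constant. So the ratio of the eigenvalues takes infinitely many values. Moreover, if an element $h$ of a Levi subgroup of $\G$ is projected to a factor $\PGL_2$ of its adjoint quotient, the ratio of the eigenvalues of the image is a root of $\chi(h)$. We write $\G_\alpha$ for the subgroup of rank $1$ attached to a root $\alpha$, and $W$ for the Weyl group.

\begin{lemma}
Case (D) does not occur.
\end{lemma}

\begin{proof}
Let $\varphi(g,g')=\chi(g^{-1}g')$. This morphism is nonconstant. It is constant on double cosets of $M$, because $M$ is embedded diagonally. Let $(t,t')\in\Sigma$. Conjugating $t'$ by $\G_\alpha$ and using \eqref{Eq:sl2}, we see that every root $\alpha$ is trivial on $t$ or on $t'$. Since $\Sigma$ is invariant under $W\times W$, each $W$-orbit of roots is entirely trivial on $t$ or entirely trivial on $t'$. Each orbit spans the root space, so only finitely many $(t,t')\in\Sigma$ have $t\ne1\ne t'$.

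An element $a\in S$ is unipotent if and only if $\theta(a)$ is. So the pairs in Lemma \ref{Lm:sigma} satisfy $t=1$ if and only if $t'=1$. Hence $\varphi(\mathcal A)$ is finite, contrary to that lemma.
\end{proof}

\begin{lemma}
Case (E) does not occur.
\end{lemma}

\begin{proof}
The ultraproduct $\theta$ is an automorphism of $\G$ of the same type. The morphism $\varphi(g)=\chi(g^{-1}\theta(g))$ is constant on double cosets of $\G^\theta$.

The image of $\varphi$ has dimension at least $2$. Indeed, $\chi$ has finite fibers on a torus, so it suffices to find a $\theta$-stable torus on which $t\mapsto t^{-1}\theta(t)$ has an image of dimension at least $2$. For $\mathrm{SO}_m$ and $B_kB_{m-k-1}$, the automorphism $\theta$ inverts a torus of dimension $m-1$ and at least $3$, respectively. In the other types, the ranks of $\G$ and $\G^\theta$ differ by at least $2$, and any $\theta$-stable maximal torus will do.

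By Lemma \ref{Lm:sigma}, we get a contradiction once we show that $\dim\Sigma\le1$. Choose a $\theta$-stable Borel subgroup and a $\theta$-stable maximal torus $\T$ in it. This is possible since $\theta$ is semisimple or a standard graph automorphism.

Suppose that $\Phi=A_2$ and $\Sigma=\T$. Then $\varphi$ is a class function, as semisimple elements are dense. It is then invariant under multiplication by all conjugates of $\G^\theta$, and so constant, which is false.

If $\Phi\ne A_2$, there is a simple root $\alpha$ such that $\beta=\theta(\alpha)$ is orthogonal to $\alpha$. Let $t\in\T$ satisfy $\alpha(t)\ne1\ne\beta(t)$, and let $b=g^{-1}tg$ with $g\in\G_\alpha$. Then $b^{-1}\theta(b)$ lies in the Levi subgroup $\T\G_\alpha\G_\beta$. Its image in the factor $\PGL_2$ belonging to $\beta$ has the form \eqref{Eq:sl2}, with $\lambda=\beta(t)$, $\mu=\alpha(t)$, and $\theta(g)$ in place of $g$. So $t\notin\Sigma$. Consequently, for $t\in\Sigma$, every $W$-conjugate of $\{\alpha,\beta\}$ contains a root trivial on $t$.

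In type $A_{m-1}$ with $m\ge4$, these conjugates are all the orthogonal pairs, so $t$ has at most two distinct eigenvalues on the natural module. In type $D_m$, after a relabeling if $m=4$, they include all pairs $\{e_i-e_j,e_i+e_j\}$, so $t_i=t_j^{\pm1}$ for all $i,j$. In type $E_6$, they are again all the orthogonal pairs. If a root is nontrivial on $t$, then the subsystem $A_5$ orthogonal to it is trivial on $t$. In each case $\dim\Sigma\le1$.
\end{proof}

This completes the proof of Proposition \ref{Pr:bounded}.

\section{Classifying simple loops}\label{Sec:main}

We first record what has been proved about almost simple groups. Here $Q$ need not be simple, and its translations need not generate $G$.

\begin{theorem}\label{Th:overgroup}
Let $Q$ be a loop of sufficiently large order $n$, and let $G$ be an almost simple primitive group on $Q$ containing $\mlt Q$. Then $G$ contains $A_n$, or the socle of $G$ is $\PSL_d(q)$ acting on the points of a projective space, or $Q$ is a Paige loop.
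\end{theorem}

\begin{proof}
Suppose that there are counterexamples of unbounded order. By the classification of finite simple groups, we may assume that their socles are alternating, or classical of dimension tending to infinity, or of a fixed Lie type with $q\to\infty$. The first possibility contradicts Proposition \ref{Pr:alt}, the second Propositions \ref{Pr:classical} and \ref{Pr:parabolic}, and the third Proposition \ref{Pr:bounded}.
\end{proof}

\begin{theorem}\label{Th:main}
There is a constant $n_0$ such that every finite simple loop $Q$ of order $n>n_0$ satisfies one of the following:
\begin{enumerate}
\item[(S1)] $Q$ is a simple group.
\item[(S2)] $Q$ is a Paige loop, and $\mlt Q=\mathrm P\Omega_8^+(q)$.
\item[(S3)] $Q$ is the circle loop of a simple algebra over a prime field, and $\mlt Q$ is of affine type.
\item[(S4)] $Q\cong D^*/\F_q^*$ for a semifield $D$ of dimension $d\ge3$ over $\F_q$, and $\PSL_d(q)\le\mlt Q\le\PGL_d(q)$.
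\item[(S5)] $\mlt Q$ is $A_n$ or $S_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $Q$ is not a group. By Theorem \ref{Th:reduction}, $\mlt Q$ is affine or almost simple. In the affine case, Proposition \ref{Pr:affine} gives (S3). In the almost simple case, Theorem \ref{Th:overgroup} gives (S5), (S2), or $\PSL_d(q)\le\mlt Q\le\mathrm{P\Gamma L}_d(q)$ acting on points. Dr\'apal \cite{D2} proved that a loop of order $q+1$ with $\mlt Q\le\mathrm{P\Gamma L}_2(q)$ is an abelian group when $q\ge5$. So $d\ge3$, and Proposition \ref{Pr:semifield} gives (S4).
\end{proof}

A loop with a simple multiplication group is simple, since the translations by elements of a normal subloop act trivially on the quotient. We therefore have:

\begin{corollary}
With finitely many exceptions, a nonabelian finite simple group that is the multiplication group of a loop is $A_n$, $\PSL_d(q)$ with $d\ge3$, or $\mathrm P\Omega_8^+(q)$.
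\end{corollary}

Two remarks on the statement of Theorem \ref{Th:main} are in order.

\subsubsection*{All five families are infinite}

This is clear for (S1) and (S2). It is proved in \cite{Na} for (S4), and in \cite{DK} for (S5). Here is an example of order $p^5$ in (S3), for every prime $p$.

Fix $i\in\F_{p^2}\setminus\F_p$ and an injective $\F_p$-linear map $d:\F_{p^2}\to\F_{p^3}$ whose image does not contain $1$. On $A=\F_{p^2}\oplus\F_{p^3}$ define
\begin{displaymath}
    (x_1,x_2)(y_1,y_2)=(i\Tr(x_2)\,y_1,\ x_2\,d(y_1)),
\end{displaymath}
where $\Tr$ is the trace to $\F_p$. The elements $1+i\Tr(x_2)$ and $1+d(y_1)$ are never zero. So $y+xy=0$ forces $y=0$, and $x+xy=0$ forces $x=0$. Hence $Q=(A,\circ)$ is a loop.

Let $I\ne0$ be an ideal. Its projection to $\F_{p^3}$ is nonzero and invariant under multiplication by $\im d$, so it is all of $\F_{p^3}$. Multiplying on the right, we see that $I$ also projects onto $\F_{p^2}$. Multiplying on the left by $0\oplus\ker\Tr$, we see that $I$ contains $0\oplus(\ker\Tr)(\im d)$, which spans $0\oplus\F_{p^3}$. So $I=A$, and the linear parts of $\mlt Q$ act irreducibly. The group $\mlt Q$ contains the additive translations $L_{(x_1,0)}$, and hence all additive translations. It is thus primitive of affine type.

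\subsubsection*{The exceptional loops}

The constant $n_0$ cannot be omitted, because $M_{24}$ is the multiplication group of a loop of order $24$ \cite{Na}. By Theorem \ref{Th:reduction} and Proposition \ref{Pr:affine}, every exception has an almost simple multiplication group. We have not determined the exceptions.

\begin{problem}
Find all finite simple loops that satisfy none of (S1)--(S5).
\end{problem}

\section{Solvability}\label{Sec:solv}

Following \cite{SV}, a loop is \emph{classically solvable} if it has a subnormal series whose factors are commutative groups. It is \emph{congruence solvable} if it is an iterated abelian extension.

\begin{theorem}\label{Th:solvable}
Up to isomorphism, the set $\mathcal F$ of nonassociative finite simple loops with a solvable inner mapping group is finite.
\end{theorem}

\begin{proof}
Let $Q\in\mathcal F$ be large, and apply Theorem \ref{Th:main}. In (S2), (S4) and (S5), the group $\inn Q$ involves $\Omega_7(q)$, $\PSL_{d-1}(q)$ and $A_{n-1}$, respectively, so it is not solvable. In (S3), $\mlt Q$ is an extension of an abelian group by $\inn Q$, so it is solvable. By Vesanen's theorem \cite{V3}, $Q$ is then classically solvable, a contradiction.
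\end{proof}

The inner mapping group of a subloop or a quotient of $Q$ is a section of $\inn Q$. This yields:

\begin{corollary}
A finite loop with a solvable inner mapping group is classically solvable, unless one of its composition factors belongs to the finite set $\mathcal F$.
\end{corollary}

Finally, we answer Problems 3.5 and 5.4 of \cite{SV} in the affirmative. Neither finiteness nor the classification is needed here.

\begin{proposition}\label{Pr:SV}
Let $Q$ be a loop with $\inn Q$ solvable of derived length $\ell$.
\begin{itemize}
\item[(i)] If $Q$ is an abelian extension of $A$ by $F$, and $\mlt F$ is solvable of derived length $k$, then $\mlt Q$ is solvable of derived length at most $k+\ell+1$.
\item[(ii)] If $Q$ is congruence solvable, then $\mlt Q$ is solvable.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \cite[Lemma 3.3]{SV}, each $\gamma\in\mlt Q$ acts on $A\times F$ as $(a,x)\mapsto(c_x+\gamma_x(a),C(x))$, with $c_x\in A$, $\gamma_x\in\aut A$ and $C\in\mlt F$. So the stabilizer of the block $A\times1$ induces on it a group of affine maps. This group contains all translations of $A$, which are induced by the $L_{(b,1)}$. It is therefore an extension of $A$ by a quotient of $\inn Q$, and has derived length at most $\ell+1$. The $k$th derived subgroup of $\mlt Q$ stabilizes the block, so the $(k+\ell+1)$st derived subgroup fixes the neutral element. Being normal in a transitive group, it is trivial.

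(ii) This follows from (i) by induction, as in \cite[Proposition 5.5]{SV}, since $\inn F$ is a quotient of $\inn Q$.
\end{proof}

\begin{problem}
Does $\mathcal F$ consist only of the nonassociative loops of order $5$?
\end{problem}

\end{document}
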